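\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HFLa}{\widehat{\mathrm{HFL}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Mah}{\mathrm{m}}

\title{Link Floer homology, planar dimers, and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the rank of the link Floer homology of a non-split
alternating link bounds all of its Kashaev invariants:
$|\br{L}_N|\leq\det(L)^{N-1}$. As a consequence, the Volume Conjecture
implies the Vol-Det Conjecture. The main tool is a sharp lower bound,
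in terms of the Lobachevsky function, for the number of perfect
matchings of an arbitrary planar bipartite graph. This bound also
gives the Vol-Det inequality, with no unproved hypothesis, for
right-angled volumes and for biperiodic links whose octahedral
triangulation is geometric.
\end{abstract}

\maketitle

\section{Introduction}

Link Floer homology~\cite{OSzLinks} assigns to an $\ell$-component
link $L\subset S^3$ a finite-dimensional multi-graded vector space
$\HFLa(L)$ over $\Z/2\Z$. Ozsv\'ath and Szab\'o~\cite{OSzThurston}
proved that the gradings in which it is non-zero determine the
Thurston norm of $S^3-L$. When $L$ has a connected alternating
projection, the Alexander polynomial determines the rank in every
grading~\cite{OSzAlt}, \cite[Theorem~1.2]{OSzThurston}, and the total
is
\begin{equation}\label{eq:Rank}
\rank\HFLa(L)=2^{\ell-1}\det(L).
\end{equation}

The shape of $\HFLa(L)$ thus measures the surfaces in the link
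complement. One expects its size to measure the complement itself, by
bounding the Gromov norm, which for a hyperbolic link is a multiple of
the volume. For alternating links there is a precise prediction.
Following experiments of Dunfield, Champanerkar, Kofman and
Purcell~\cite{CKPmax} proposed the {\em Vol-Det Conjecture}: every
hyperbolic alternating link satisfies
\begin{equation}\label{eq:VolDet}
\vol(S^3-L)<2\pi\log\det(L).
\end{equation}
They also showed that the constant $2\pi$ cannot be lowered.

A second prediction about the volume comes from quantum topology.
Kashaev's invariant $\br{L}_N$, defined for $N\geq 2$
in~\cite{Kashaev}, is the value of the normalized $N$-colored Jones
polynomial at $e^{2\pi i/N}$~\cite{MM}. The {\em Volume
Conjecture}~\cite{KashaevVol,MM} asserts that
$\frac{2\pi}{N}\log|\br{L}_N|$ tends to $\vol(S^3-L)$ when $L$ is
hyperbolic. Our main result is the inequality which results when the
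volume in \eqref{eq:VolDet} is replaced by this growth rate. In fact, a
bound holds for each $N$ separately.

\begin{theorem}\label{thm:Main}
Let $L$ be an $\ell$-component link with a connected alternating
projection, and put $r=2^{1-\ell}\rank\HFLa(L)=\det(L)$. For every
$N\geq2$, the invariant $\br{L}_N$ is a sum of at most $r^{N-1}$ roots
of unity. In particular,
$$|\br{L}_N|\leq r^{N-1}.$$
Moreover, if $r\geq 2$, then
$$\limsup_{N\to\infty}\frac1N\log|\br{L}_N|\leq\log(r-1).$$
\end{theorem}

Equality holds for $N=2$. The same bound applies to the Galois
conjugates of $\br{L}_N$, that is, to the values of the $N$-colored
Jones polynomial at all primitive $N$-th roots of unity.

\begin{cor}\label{cor:VolDet}
The Volume Conjecture implies the Vol-Det Conjecture. More precisely,
a hyperbolic alternating link satisfies \eqref{eq:VolDet} as soon as
$\vol(S^3-L)\leq\limsup\frac{2\pi}{N}\log|\br{L}_N|$.
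\end{cor}

Behind Theorem~\ref{thm:Main} is a statement about graphs. A {\em
fractional perfect matching} of a graph is an assignment of numbers
$p_e\geq0$ to its edges, with sum one at each vertex. We write
$$\Phi(p)=\frac1\pi\sum_e\Lambda(\pi p_e),\qquad\text{where}\quad
\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt$$
is the Lobachevsky function.

\begin{theorem}\label{thm:Planar}
Let $G$ be a finite planar bipartite graph, possibly with multiple
edges, and give its edges weights $w_e>0$. For every fractional
perfect matching $p$ of $G$,
$$\log\sum_{M}\prod_{e\in M}w_e\ \geq\ \Phi(p)+\sum_e p_e\log w_e,$$
where $M$ runs over the perfect matchings of $G$.
\end{theorem}

The inequality is asymptotically an equality for the square and
hexagonal lattices, and it fails for non-planar graphs; see
Section~\ref{sec:Examples}. Since $\Lambda$ computes hyperbolic
volumes, it also has consequences that do not involve the Volume
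Conjecture. The first concerns the {\em right-angled volume}
of~\cite{CKPright}, which in the following situation is $2\vol(\Pi)$.

\begin{theorem}\label{thm:Right}
Suppose that $L$ has an alternating projection which is the
one-skeleton of an ideal right-angled hyperbolic polyhedron $\Pi$.
Then $2\vol(\Pi)<2\pi\log\det(L)$.
\end{theorem}

The second concerns links in a thickened torus. For these, the role of
$\log\det(L)$ is played by the Mahler measure $\Mah(P)$ of the
characteristic polynomial $P(z,w)$ of a dimer model. The definitions
are recalled in Section~\ref{sec:Volume}.

\begin{theorem}\label{thm:Torus}
Let $L\subset T^2\times(-1,1)$ be a hyperbolic link with an
alternating projection to $T^2$ whose regions are disks. If its
octahedral triangulation is geometric, then
$$\vol\big((T^2\times(-1,1))-L\big)\leq2\pi\,\Mah(P).$$
\end{theorem}

This is the toroidal form of the Vol-Det
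Conjecture~\cite{CKPbi,CKL}. By~\cite{CKPbi}, the hypothesis holds for
all semi-regular links without bigons.

These results have several precursors. Inequality~\eqref{eq:VolDet} is
known for two-bridge links and alternating three-braids~\cite{Burton},
and for some families obtained from explicit evaluations of Mahler
measures~\cite{CKL}. Stoimenow~\cite{Stoimenow} proved it in general
with a constant near $28.7$ in place of $2\pi$. Garoufalidis and
L\^e~\cite{GL} bounded the growth rate of $\br{L}_N$ by a multiple of
the crossing number; to our knowledge, no bound by the determinant was
available. For arbitrary bipartite graphs, lower bounds of the same
form as Theorem~\ref{thm:Planar}, with a different function in place
of $\Phi$, are due to Schrijver~\cite{Schrijver} and
Gurvits~\cite{Gurvits}. The function $\Phi$ itself appears as an exact
entropy for the square lattice in work of Cohn, Kenyon and
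Propp~\cite{CKPr}, and for isoradial graphs in work of
Kenyon~\cite{Kenyon}.

Our method is to count $n$-tuples of perfect matchings with phases.
The count is the state sum for a quantum $\mathfrak{sl}_n$
web~\cite{MOY,Sikora}, and the connection between webs and tuples of
matchings comes from~\cite{FLL,DKS}. We evaluate it at
$q=e^{\pi i/(n+1)}$. It is well known that the associated fusion
category has only invertible simple objects, and this suggests that
every planar web is given by a product formula. We prove that formula
directly. Its value turns out to be exactly the modulus of a term in
Kashaev's state sum for $N=n+1$, in the form described by
Yokota~\cite{Yokota}.

We do not prove \eqref{eq:VolDet} itself. What remains is the
following statement, which mentions neither determinants nor quantum
invariants. Here $G(D)$ is the graph of crossings and regions defined
in Section~\ref{sec:Background}.

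\begin{conj}\label{conj:Angles}
If $D$ is a projection of a hyperbolic link $L$, then $G(D)$ has a
fractional perfect matching $p$ with $\vol(S^3-L)\leq2\pi\Phi(p)$.
\end{conj}

Our proofs show that this conjecture follows from the Volume
Conjecture, and that it implies the Vol-Det Conjecture.

Section~\ref{sec:Background} recalls Kauffman states and Kashaev's
state sum. Theorems~\ref{thm:Main} and~\ref{thm:Planar} are proved in
Section~\ref{sec:Proof}, and Theorems~\ref{thm:Right}
and~\ref{thm:Torus} in Section~\ref{sec:Volume}.
Section~\ref{sec:Examples} contains examples.

\section{Background on matchings and Kashaev's invariant}
\label{sec:Background}

\subsection{Definitions}
Let $G$ be a bipartite graph in the plane, with $\nu$ black and $\nu$
white vertices. Edges are always oriented from black to white. The
number of perfect matchings is denoted by $Z(G)$.

Fix $N\geq2$, and set
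$$n=N-1,\qquad q=e^{\pi i/N},\qquad
[j]=\frac{q^j-q^{-j}}{q-q^{-1}},\qquad [j]!=[1][2]\cdots[j].$$
The numbers $[1],\dots,[n]$ are positive, and $[n]=1$.

An {\em $n$-fold matching} of $G$ is an assignment $k$ of integers
$k_e\geq0$ to the edges, with sum $n$ at each vertex. Thus $k/n$ is a
fractional perfect matching. Put $s(a)=\prod_{j=1}^a2\sin(\pi j/N)$.
Since $s(n)=N$ and $\sum k_e=n\nu$, we can define
\begin{equation}\label{eq:Weight}
W(k)=\frac{([n]!)^\nu}{\prod_e[k_e]!}=\frac{N^\nu}{\prod_es(k_e)}.
\end{equation}
Comparing the sum $\log s(a)$ with an integral gives
$-\log s(a)=\frac N\pi\Lambda(\pi a/N)+O(\log N)$, uniformly for
$0\leq a\leq n$. Hence, for fixed $G$ and uniformly in $k$,
\begin{equation}\label{eq:Asymptotic}
\log W(k)=N\,\Phi(k/n)+o(N).
\end{equation}

\subsection{Kauffman states}
Let $D$ be a connected link projection with $c\geq1$ crossings. Cut it
open at a point of an edge, to obtain a $(1,1)$-tangle. There are then
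$c$ bounded regions and two unbounded ones. Let $G(D)$ be the plane
graph with a white vertex for each crossing, a black vertex for each
bounded region, and an edge for each corner of a bounded region.

The perfect matchings of $G(D)$ are the {\em Kauffman states} of $D$.
They correspond to the spanning trees of a checkerboard
graph~\cite{Kauffman}. If $D$ is alternating, their number is the
determinant~\cite{Crowell}, wherever the cut is made:
\begin{equation}\label{eq:States}
Z(G(D))=\det(L).
\end{equation}

\subsection{Kashaev's state sum}
We recall the definition of $\br{L}_N$ from~\cite{Kashaev,MM}, in the
form used in~\cite{Yokota} and~\cite[\S2]{Ohtsuki}. We will not need
to know which roots of unity occur in it.

Orient the tangle, and place it so that its two ends, and both strands
at each crossing, point downward. Divide it into segments at the
crossings, caps and cups. A {\em labeling} assigns an element of
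$\Z/N\Z$ to each segment, with $0$ at both ends. The invariant
$\br{L}_N$ is the sum, over all labelings, of the product of the
following local weights.

\begin{itemize}
\item A cap or cup has weight a root of unity if the labels obey the
following rule, and weight zero otherwise. If the strand runs from
right to left, the two labels agree. If it runs from left to right,
then the label rises by one along a cap, and drops by one along a cup.

\item At a crossing, let $i,j,k,l$ be the upper left, upper right,
lower left and lower right labels. Attach to the top, right, bottom
and left corners the residues in $\{0,\dots,N-1\}$ of
$$i-j,\qquad j-l,\qquad l-k-1,\qquad k-i,$$
respectively. The weight is zero unless these four residues
$a_1,\dots,a_4$ have sum $N-1$. In that case it is a root of unity
times $N/\big(s(a_1)s(a_2)s(a_3)s(a_4)\big)$.
\end{itemize}

The next lemma is essentially due to Yokota~\cite{Yokota}. We include
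a proof.

\begin{lemma}\label{lem:Support}
There are a set $\mathcal S$ of $n$-fold matchings of $G(D)$, and
roots of unity $\omega_k$, such that
$\br{L}_N=\sum_{k\in\mathcal S}\omega_kW(k)$.
\end{lemma}

\begin{proof}
Fix a labeling of non-zero weight and a region $R$. Walk along
$\partial R$ with $R$ on the left, and read off the labels. The total
change of label is zero; this holds also for an unbounded region,
because both ends are labeled $0$. At each corner, the residue is
minus the change of label, except at the bottom corner of a crossing,
where it is one less than this. Bottom corners are exactly the corners
at which the walk passes a local maximum, and it passes them heading
west.

Now modify the reading by adding $1$ on each upward-oriented segment
which the walk traverses upward. These segments do not end at
crossings. By the rule for caps and cups, the modified label drops by
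one at a cap passed heading west, rises by one at a cup passed heading
west, and does not change at a cap or cup passed heading east. The sum
of the residues of $R$ is therefore congruent modulo $N$ to
$$\#\{\text{minima passed heading west}\}
-\#\{\text{maxima passed heading west}\}.$$
This is minus the rotation number of the walk, which for a bounded
region is $-1$.

Each of the $c$ bounded regions thus has residue sum at least $N-1$.
The sum of all the residues, counted by crossings, is $c(N-1)$. So
every bounded region has sum exactly $N-1$, and all the residues in
the unbounded regions vanish. In other words, the residues form an
$n$-fold matching $k$ of $G(D)$. By \eqref{eq:Weight}, the weight of
the labeling is a root of unity times $W(k)$. Finally, $k$ determines
the labeling, because $D$ is connected and the ends are labeled $0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:Main} and~\ref{thm:Planar}}
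\label{sec:Proof}

Both theorems will follow from one identity.

\begin{prop}\label{prop:Identity}
Let $G$ be a plane bipartite graph. One can assign an integer
$d(M_1,\dots,M_n)$ to each $n$-tuple of perfect matchings of $G$ so
that, for every $n$-fold matching $k$,
$$\sum_{M_1+\dots+M_n=k}q^{d(M_1,\dots,M_n)}=W(k).$$
Here a matching is identified with its indicator function. In
particular, the sum has at least $W(k)$ terms.
\end{prop}

This is trivial for $n=1$, so we assume $n\geq2$ while proving it. We
first treat regular graphs, using three lemmas.

A {\em web} is a finite $n$-regular bipartite graph $\Gamma$ embedded
in the plane. A {\em coloring} is an ordered partition
$(M_1,\dots,M_n)$ of its edges into perfect matchings; the edges of
$M_i$ have color $i$. For $i\neq j$, the components of $M_i\cup M_j$
are simple closed curves, called {\em $(i,j)$-cycles}. Orient them so
that the edges of color $i$ are traversed forward, and hence those of
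color $j$ backward. Let $\rho_{ij}$ be the number of counterclockwise
$(i,j)$-cycles minus the number of clockwise ones. Then
$\rho_{ji}=-\rho_{ij}$. Define
$$d=\sum_{i<j}\rho_{ij},\qquad
\br{\Gamma}=\sum_{\text{colorings}}q^d.$$
Clearly $\br{\Gamma}$ is multiplicative under disjoint union, however
the components are nested. We put $x_i=q^{n+1-2i}$, so that
$$\sum_{i=1}^nx_i=\sum_{i=1}^nx_i^{-1}=[n].$$

To {\em switch} an $(i,j)$-cycle is to exchange the colors $i$ and $j$
along it. We write $c(e)$ for the color of an edge $e$.

\begin{lemma}\label{lem:Switch}
Let $C$ be an $(a,a+1)$-cycle containing the edge $e$. If $C$ is
counterclockwise when oriented along $e$, then switching $C$ preserves
$q^d\,x_{c(e)}^{-1}$. If it is clockwise, then switching $C$ preserves
$q^d\,x_{c(e)}$.
\end{lemma}

\begin{proof}
Draw the edges as smooth arcs with distinct directions at each vertex.
By the theorem of turning tangents,
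$$2\pi\rho_{ij}=\sum_{e'\in M_i}t(e')-\sum_{e'\in M_j}t(e')
+\sum_v\theta_v.$$
Here $t(e')$ is the total turning along $e'$, and the exterior angle
$\theta_v$ depends only on $v$ and on the ordered pair of edges of
colors $i$ and $j$ at $v$. It follows that, for $j\notin\{a,a+1\}$,
the switch does not change $\rho_{aj}+\rho_{a+1,j}$. These two terms
enter $d$ with the same sign. So the only change in $d$ comes from
$\rho_{a,a+1}$, where the orientation of $C$ is reversed.

If $c(e)=a$ before the switch, then $d$ drops by $2$ in the
counterclockwise case and rises by $2$ in the clockwise case. Since
$x_{a+1}=q^{-2}x_a$, this is the claim. The case $c(e)=a+1$ is the
inverse operation.
\end{proof}

If the unbounded face lies on the right of an edge $e$, then every
simple closed curve in $\Gamma$ through $e$, oriented along $e$, is
counterclockwise. We use this repeatedly.

\begin{lemma}\label{lem:Sphere}
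The number $\br{\Gamma}$ depends only on the embedding of $\Gamma$ in
the oriented two-sphere.
\end{lemma}

\begin{proof}
It is enough to move the point at infinity across a single edge $e$,
from its right to its left. Let $S_i$ be the contribution of the
colorings with $c(e)=i$, before the move. Switching the
$(i,i+1)$-cycle through $e$ is a bijection from these to the colorings
with $c(e)=i+1$. By Lemma~\ref{lem:Switch}, $S_i=\gamma x_i$ for some
$\gamma$ independent of $i$.

The move affects only the cycles through $e$, which change from
counterclockwise to clockwise when oriented along $e$. If $c(e)=i$, it
therefore lowers $\rho_{ij}$ by $2$ for every $j\neq i$, and changes
$d$ by $-2(n-i)+2(i-1)=-2(n+1-2i)$. So $S_i$ is replaced by
$\gamma x_i^{-1}$, and the sum over $i$ is unchanged.
\end{proof}

Suppose that distinct edges $e=bw$ and $e'=b'w'$ of a connected web
$\Gamma$ have the same face $f$ on their right. Choose an arc in $f$
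from $e$ to $e'$. The {\em saddle move} along this arc replaces $e$
and $e'$ by edges $g=bw'$ and $g'=b'w$, which run along the two sides
of the arc. The result is again a web. The edges $g$ and $g'$ have a
common face on their left, namely the one containing the arc.

\begin{lemma}\label{lem:Saddle}
If $\Gamma'$ is obtained from $\Gamma$ by a saddle move, then
$\br{\Gamma}=\br{\Gamma'}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Sphere}, we can put the point at infinity in $f$,
and in the part of $f$ lying on the right of $g$. We then have the
following facts.
\begin{enumerate}
\item[(a)] A cycle through $e$, $e'$ or $g$, oriented along that edge,
is counterclockwise.
\item[(b)] A cycle through $g'$ but not $g$, oriented along $g'$, is
clockwise. Indeed, it does not separate infinity from the face on the
left of $g$, which is also the face on the left of $g'$.
\item[(c)] If $e$ and $e'$ have different colors $i$ and $j$, they lie
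on different $(i,j)$-cycles. Indeed, they have a common face on the
same side, so a cycle containing both traverses both forward or both
backward. The same is true of $g$ and $g'$.
\end{enumerate}

Let $S_{ij}$ be the contribution to $\br{\Gamma}$ of the colorings
with $(c(e),c(e'))=(i,j)$. Define $S'_{ij}$ in the same way, using
$\Gamma'$, $g$ and $g'$.

Suppose first that $i\neq j$, and let $\sigma$ be the transposition of
$a$ and $a+1$. Switch the $(a,a+1)$-cycles that pass through $e$ or
$e'$. By (c), no such cycle contains both edges. This gives a
bijection from the colorings of type $(i,j)$ to those of type
$(\sigma i,\sigma j)$. By (a) and Lemma~\ref{lem:Switch}, it preserves
$q^d x_{c(e)}^{-1}x_{c(e')}^{-1}$. The same operation on $\Gamma'$
preserves $q^dx_{c(g)}^{-1}x_{c(g')}$, by (a) and (b). Adjacent
transpositions generate a group acting transitively on ordered pairs
of distinct colors. Hence there are numbers $\alpha$ and $\beta$ with
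\begin{equation}\label{eq:OffDiagonal}
S_{ij}=\alpha\,x_ix_j,\qquad S'_{ij}=\beta\,x_ix_j^{-1}
\qquad(i\neq j).
\end{equation}

Next, the colorings of type $(i,i)$ of $\Gamma$ and of $\Gamma'$
correspond in the obvious way. Fix such a coloring and a color
$j\neq i$. If $e$ and $e'$ lie on different $(i,j)$-cycles, the saddle
merges two counterclockwise cycles into one counterclockwise cycle. If
they lie on the same cycle, the saddle splits this counterclockwise
cycle into a counterclockwise cycle through $g$ and a clockwise cycle
through $g'$. In either case $\rho_{ij}$ drops by one. Summing over
$j$, we find that the weight $q^d$ in $\Gamma$ is $x_i$ times the
weight in $\Gamma'$.

Choose a color $l=i\pm1$, and sort the colorings of type $(i,i)$ into
two classes. In the first, $e$ and $e'$ lie on different
$(i,l)$-cycles. Switching the one through $e'$ identifies this class,
by (c), with the colorings of $\Gamma$ of type $(i,l)$. By
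Lemma~\ref{lem:Switch} and \eqref{eq:OffDiagonal}, it contributes
$S_{il}\,x_i/x_l=\alpha x_i^2$ to $S_{ii}$. In the second class, $g$
and $g'$ lie on different $(i,l)$-cycles. Switching the one through
$g'$ identifies this class with the colorings of $\Gamma'$ of type
$(i,l)$, so it contributes $S'_{il}\,x_l/x_i=\beta$ to $S'_{ii}$.
Therefore
$$S_{ii}=\alpha x_i^2+\beta x_i,\qquad S'_{ii}=\alpha x_i+\beta.$$

Combining this with \eqref{eq:OffDiagonal}, we obtain
$$\br{\Gamma}=\alpha[n]^2+\beta[n],\qquad
\br{\Gamma'}=\beta[n]^2+\alpha[n].$$
These agree, because $[n]=1$.
\end{proof}

\begin{prop}\label{prop:Web}
A web with $2\nu$ vertices has $\br{\Gamma}=([n]!)^\nu$.
\end{prop}

\begin{proof}
If $\nu=1$, the web consists of $n$ parallel edges. A coloring is a
permutation $\sigma$, and each pair of edges contributes $\pm1$ to $d$
according to whether it is an inversion. So
\begin{equation}\label{eq:Theta}
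\br{\Gamma}=\sum_{\sigma\in S_n}
q^{\binom n2-2\,\mathrm{inv}(\sigma)}=[n]!.
\end{equation}

A {\em bundle} is a sequence of distinct edges
$\epsilon_1,\dots,\epsilon_m$, all joining the same vertices $b$ and
$w$, such that for $j<m$ the face on the left of $\epsilon_j$ is a
bigon bounded by $\epsilon_j$ and $\epsilon_{j+1}$. We argue by
induction on $\nu$, and for fixed $\nu$ by downward induction on the
largest size $m$ of a bundle. Disconnected webs are handled by
multiplicativity. So let $\Gamma$ be connected, with $\nu>1$. Then
$m<n$.

Take a bundle of size $m$, and let $f$ be the face on the left of
$\epsilon_m$. Let $e$ and $e'$ be the edges next to $\epsilon_m$ along
$\partial f$, at $b$ and at $w$ respectively. Neither belongs to the
bundle, since $m<n$, and both have $f$ on their right. They are
distinct, for otherwise $f$ would be a bigon and the bundle could be
extended. The saddle move along an arc parallel to $\epsilon_m$ adds
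an edge to the bundle. By Lemma~\ref{lem:Saddle} it preserves
$\br{\Gamma}$, and this completes the induction.
\end{proof}

\vskip.2cm
\noindent{\bf Proof of Proposition~\ref{prop:Identity}.}
The symmetric difference of two perfect matchings $M_i$ and $M_j$ of
$G$ is a disjoint union of cycles. Define $\rho_{ij}$ from these
cycles as before, and set $d(M_1,\dots,M_n)=\sum_{i<j}\rho_{ij}$.

Let $\Gamma$ be the web obtained by replacing each edge $e$ of $G$ by
$k_e$ parallel edges. A coloring of $\Gamma$ consists of a tuple with
$M_1+\dots+M_n=k$, together with an ordering, for each $e$, of the
$k_e$ colors whose matchings contain $e$. Its $(i,j)$-cycles are the
cycles of the symmetric difference of $M_i$ and $M_j$, slightly
displaced, together with one bigon for each common edge. Only the
bigons depend on the orderings. Summing over these as in
\eqref{eq:Theta} gives
$$\br{\Gamma}=\prod_e[k_e]!\sum_{M_1+\dots+M_n=k}q^{d(M_1,\dots,M_n)}.$$
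Now apply Proposition~\ref{prop:Web} and \eqref{eq:Weight}.
\qed

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Planar}.}
The fractional perfect matchings form a rational polytope, so by
continuity we may assume that $p$ is rational. Choose $n$ so that
$k=np$ is integral. Expanding the $n$-th power, and keeping only the
tuples with sum $k$, we get from Proposition~\ref{prop:Identity} that
$$\Big(\sum_M\prod_{e\in M}w_e\Big)^n\geq W(k)\prod_ew_e^{k_e}.$$
Take logarithms, divide by $n$, and let $n\to\infty$ through such
values. The result follows from \eqref{eq:Asymptotic}.
\qed

\vskip.2cm
Passing to a cyclic cover improves the unweighted inequality slightly.

\begin{lemma}\label{lem:Ring}
Let $e$ be an edge of a planar bipartite graph $G$. Suppose that $A$
perfect matchings contain $e$ and that $B$ do not. Then
$\Phi(p)\leq\log\max(A,B)$ for every fractional perfect matching $p$.
\end{lemma}

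\begin{proof}
Take $m$ copies of $G-e$, indexed by $\Z/m\Z$. Join the black endpoint
of $e$ in each copy to the white endpoint of $e$ in the next. The
resulting graph $G_m$ is bipartite. It is also planar, since the
endpoints of $e$ lie on a common face of $G-e$.

Each copy has as many black vertices as white ones, so a perfect
matching of $G_m$ uses all of the $m$ new edges or none of them. Thus
$Z(G_m)=A^m+B^m$. The lift of $p$ to $G_m$ is a fractional perfect
matching, and Theorem~\ref{thm:Planar} gives
$m\Phi(p)\leq\log(A^m+B^m)$. Let $m\to\infty$.
\end{proof}

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Main} and
Corollary~\ref{cor:VolDet}.}
Let $D$ be a connected alternating projection of $L$; we may assume
that it has a crossing. By Lemma~\ref{lem:Support} and
Proposition~\ref{prop:Identity},
$$\br{L}_N=\sum_{k\in\mathcal S}\ \sum_{M_1+\dots+M_n=k}
\omega_k\,q^{d(M_1,\dots,M_n)}.$$
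Each $n$-tuple of Kauffman states occurs at most once on the right. By
\eqref{eq:Rank} and \eqref{eq:States}, there are $r^{N-1}$ such
tuples. This proves the first assertion.

The number of $n$-fold matchings of $G(D)$ is at most $N^{4c}$. So
Lemma~\ref{lem:Support} and \eqref{eq:Asymptotic} give, for any
connected projection,
\begin{equation}\label{eq:Growth}
\limsup_{N\to\infty}\frac1N\log|\br{L}_N|\leq\max_p\Phi(p).
\end{equation}
If $r\geq2$, some edge of $G(D)$ lies in some but not all of the
Kauffman states. Lemma~\ref{lem:Ring} then shows that
\begin{equation}\label{eq:Strict}
\max_p\Phi(p)\leq\log(r-1),
\end{equation}
which completes the proof of the theorem. A hyperbolic alternating
link is non-split and non-trivial, so it has $r\geq2$, and the
corollary follows.
\qed

\vskip.2cm
Inequalities \eqref{eq:Growth} and \eqref{eq:Strict} also justify the
two implications stated after Conjecture~\ref{conj:Angles}.

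\section{On hyperbolic volume}
\label{sec:Volume}

We use the following formula from~\cite{Milnor}. An ideal pyramid
whose dihedral angles along the base are $\phi_1,\dots,\phi_m$ has
$\sum\phi_i=\pi$, and its volume is $\sum\Lambda(\phi_i)$. We also use
that $\Lambda$ is concave on $[0,\pi/2]$.

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Right}.}
We identify crossings with vertices of $\Pi$, and regions with faces.
Fix a vertex $v_0$. Let $f_1,\dots,f_4$ be the faces at $v_0$ in
cyclic order, and let $v_i$ be the other end of the edge between $f_i$
and $f_{i+1}$. Call all the other faces {\em inner}.

Coning from $v_0$ divides $\Pi$ into ideal pyramids, one over each
inner face. For an edge $\epsilon$ of an inner face $f$, let
$\phi(f,\epsilon)$ be the dihedral angle of the pyramid over $f$ along
$\epsilon$. These angles have sum $\pi$ around each inner face. Along
each edge not containing $v_0$, there are one or two of them, and
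their sum is $\pi/2$.

Let $H$ be the plane bipartite graph whose vertices are the inner
faces and the vertices of $\Pi$ other than $v_0$, with an edge for
each corner of an inner face. If the corner $e$ of $f$ lies between
the edges $\epsilon$ and $\epsilon'$, put
$$p_e=\frac{\phi(f,\epsilon)+\phi(f,\epsilon')}{2\pi}.$$
These numbers have sum $3/4$ at each of $v_1,\dots,v_4$, and sum $1$
at every other vertex of $H$. By concavity,
$$\sum_{e}\Lambda(\pi p_e)\geq
\sum_{f,\epsilon}\Lambda(\phi(f,\epsilon))=\vol(\Pi).$$
Add a new vertex, placed at $v_0$, and join it to $v_1,\dots,v_4$ by
edges with $p_e=1/4$. We obtain a plane bipartite graph with a
fractional perfect matching $p$, and
$$\Phi(p)\geq\frac{\vol(\Pi)}{\pi}+\frac4\pi\Lambda(\pi/4).$$

Let $t_i$ be the number of perfect matchings of $H-v_i$. Cut the
projection at the edge between $f_{i+2}$ and $f_{i+3}$. Each perfect
matching of $H-v_i$ then extends to two Kauffman states, by matching
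$\{v_0,v_i\}$ with $\{f_i,f_{i+1}\}$ in either way. So
$t_i\leq\frac12\det(L)$. Applying Lemma~\ref{lem:Ring} to the new edge
at $v_1$ gives
$$\Phi(p)\leq\log\max(t_1,\,t_2+t_3+t_4)\leq\log\det(L)+\log\tfrac32.$$
Finally, $\frac4\pi\Lambda(\pi/4)>0.58>\log\frac32$.
\qed

\vskip.2cm
We turn to the torus. Let $G$ be a bipartite graph in $T^2$ whose
faces are disks, and which has a perfect matching. Choose {\em
Kasteleyn signs} on its edges, so that their product around a face of
length $2j$ is $(-1)^{j+1}$. Let $K(z,w)$ be the signed adjacency
matrix from black to white vertices, twisted by the character $(z,w)$
of $H_1(T^2)$. The {\em characteristic polynomial} is
$P(z,w)=\det K(z,w)$, and $\Mah(P)$ is the mean value of $\log|P|$ on
the torus $|z|=|w|=1$.

\begin{prop}\label{prop:Mahler}
Every fractional perfect matching $p$ of $G$ satisfies
$\Phi(p)\leq\Mah(P)$.
\end{prop}

\begin{proof}
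Lift $G$ to the plane. Let $\Omega$ be a disk made up of an
$R\times R$ block of fundamental domains, with boundary transverse to
the lifted graph. Double $\Omega$, along with the part of the graph
inside it, and exchange black and white in the second copy. Discard
any circles without vertices. The result is a planar bipartite graph
$G_R$, with $O(R)$ edges crossing $\partial\Omega$. It inherits a
fractional perfect matching from $p$, so Theorem~\ref{thm:Planar}
gives
\begin{equation}\label{eq:Lower}
\log Z(G_R)\geq2R^2\Phi(p)-O(R).
\end{equation}

Let $H$ be the subgraph formed by the vertices and the complete edges
in $\Omega$. Sorting perfect matchings by the edges they use across
$\partial\Omega$, we write $Z(G_R)$ as a sum of $2^{O(R)}$ terms
$Z(H-S)^2$. Here $S$ is a set of $O(R)$ vertices on the unbounded face
of $H$. No cycle of $H$ encloses such a vertex. So Kasteleyn's
theorem~\cite{Kasteleyn} shows that a non-zero $Z(H-S)$ equals
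$|\det A|$, where $A$ is the signed adjacency matrix of $H-S$.

Let $K_R$ be the signed adjacency matrix of the $R\times R$ cover of
$G$. The matrix $A$ is obtained from $K_R$ by changing $O(R)$ entries
and deleting $O(R)$ rows and columns. Both matrices have norm bounded
independently of $R$. By interlacing of singular values, for each
$\varepsilon>0$,
$$2\log|\det A|\leq\log\det(A^*A+\varepsilon)
\leq\log\det(K_R^*K_R+\varepsilon)+O_\varepsilon(R).$$
Now $K_R$ is unitarily equivalent to the direct sum of the matrices
$K(z,w)$ with $z^R=w^R=1$. Hence $\limsup R^{-2}\log Z(G_R)$ is at
most the mean value of $\log\det(K(z,w)^*K(z,w)+\varepsilon)$. Letting
$\varepsilon\to0$ and using monotone convergence, we obtain
\begin{equation}\label{eq:Upper}
\limsup_{R\to\infty}R^{-2}\log Z(G_R)\leq2\,\Mah(P).
\end{equation}
Compare this with \eqref{eq:Lower}.
\end{proof}

For a link projection in $T^2$, we take $G$ to be the graph with a
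vertex for every crossing and every region, and an edge for every
corner. Its characteristic polynomial is the $P$ of
Theorem~\ref{thm:Torus}.

The {\em octahedral triangulation} of the link complement has one
ideal tetrahedron for each corner, see~\cite{CKPbi}. Among its edges
are the vertical arcs joining the two strands at each crossing, and
the vertical lines through the regions. The tetrahedron of a corner
has the corresponding crossing arc and region line as opposite edges,
and these are the only places where such edges occur. The
triangulation is {\em geometric} if the complete hyperbolic structure
realizes all of its tetrahedra with positive orientation.

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Torus}.}
Opposite edges of an ideal tetrahedron have the same dihedral angle.
Let $\theta_e$ be the angle of the tetrahedron of the corner $e$ along
its crossing arc and its region line. The angles around each edge add
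up to $2\pi$, so $p_e=\theta_e/2\pi$ is a fractional perfect matching
of $G$.

Among ideal tetrahedra with one angle equal to $\theta$, the volume is
largest when the other two angles are equal~\cite{Milnor}. By the
duplication formula for $\Lambda$, this largest volume is
$$\Lambda(\theta)+2\Lambda\Big(\frac{\pi-\theta}2\Big)
=2\Lambda(\theta/2).$$
The volume of the complement is therefore at most
$\sum_e2\Lambda(\pi p_e)=2\pi\Phi(p)$. Now apply
Proposition~\ref{prop:Mahler}.
\qed

\vskip.2cm
This last argument indicates what is missing for
Conjecture~\ref{conj:Angles}. For a general link some tetrahedra may
be negatively oriented, and then their angles do not define a
fractional perfect matching.

\section{Examples}
\label{sec:Examples}

\subsection{The cube}
The one-skeleton of the cube is a web for $n=3$, with $\nu=4$. It has
$24$ colorings. The square and bigon relations for $\mathfrak{sl}_3$
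webs give $\br{\Gamma}=2[2]^2[3]$. At $q=e^{\pi i/4}$ we have
$[2]=\sqrt2$ and $[3]=1$, so this is $4=([3]!)^4$, in agreement with
Proposition~\ref{prop:Web}.

\subsection{The figure-eight knot}
For this knot, $\br{L}_N=\sum_{a=0}^{N-1}s(a)^2$
by~\cite{KashaevVol}, and knot Floer homology has rank five. For
$N=2,3,4$ the invariant takes the values $5$, $13$, $27$. The bounds
from Theorem~\ref{thm:Main} are $5$, $25$, $125$.

\subsection{Regular graphs}
Taking $p_e=1/j$ in Theorem~\ref{thm:Planar}, we see that a
$j$-regular planar bipartite graph with $2\nu$ vertices has at least
$\kappa_j^\nu$ perfect matchings, where
$$\kappa_j=\exp\Big(\frac j\pi\Lambda(\pi/j)\Big),\qquad
\kappa_3=1.3813\ldots,\qquad\kappa_4=1.7916\ldots$$
Without planarity, the optimal constants are $4/3$ and
$27/16$~\cite{Schrijver}.

Both $\kappa_3$ and $\kappa_4$ are optimal. The hexagonal and square
lattices have characteristic polynomials $1+z+w$ and $1+z+w-zw$, whose
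Mahler measures are $\log\kappa_3$ and $\log\kappa_4$;
see~\cite{Kenyon}. The graphs $G_R$ built from these lattices in the
proof of Proposition~\ref{prop:Mahler} are regular, with $\nu=2R^2$.
By \eqref{eq:Upper}, they have at most $\kappa_j^{\nu+o(\nu)}$ perfect
matchings.

\subsection{A non-planar example}
For the complete bipartite graph $K_{\nu,\nu}$, with $p_e=1/\nu$, we
have
$$\Phi(p)=\nu\log\nu-(\log2\pi-1)\nu+o(1),\qquad
\log Z=\nu\log\nu-\nu+O(\log\nu).$$
Since $\log2\pi-1<1$, the inequality of Theorem~\ref{thm:Planar} fails
for large $\nu$.

\end{document}
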